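# Source Coding for Two Decoders: The Heegard–Berger and Zhang–Berger Bounds Are Not Tight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider describing a discrete memoryless source to two decoders over noiseless links. In one scenario the decoders receive the same message and hold different side information. In the other they receive separate descriptions, which may also be pooled. The standard achievable rates for these scenarios are due to Heegard and Berger (1985) and to Zhang and Berger (1987), and we show that neither is optimal. We first derive an achievable rate for an encoder that rearranges the source sequence and sends only a bin index of the rearrangement. We then give sources whose optimal rate is $7k/4+O(\log k)$, while the Heegard–Berger bound is $2k-O(\log k)$. Finally, we give two-description problems whose excess rate is arbitrarily small, while the Zhang–Berger excess rate is arbitrarily large. No extension of either bound to a fixed number of letters is tight in general.

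## I. Introduction

### A. Motivation

A receiver that cannot decode by itself can often narrow the possibilities to a list. A helper then need not name the correct candidate, because the index of a random bin containing it suffices. Dabora and Servetto [1] based their schemes for broadcast channels with conferencing receivers on this principle. In their schemes each bin index is addressed to one receiver.

When one encoder serves two decoders, as when a server updates two caches, it needs descriptions that work well for both. The classical constructions generate these descriptions from a single-letter distribution. We ask whether that restriction costs anything.

### B. Source Coding for Two Decoders

Wyner and Ziv [2] found the rate-distortion function for one decoder with side information. Heegard and Berger [3] and Kaspi [4] considered two decoders. In [3] a single-letter achievable rate was given and shown to be optimal for degraded side information. Timo, Chan and Grant [5] corrected its extension to more than two decoders.

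The two-decoder bound is also tight when both decoders recover the whole source [6], for products of degraded sources [7], and in the cases treated in [8]–[10]. Sun and Jafar [11] studied the lossless problem in which the encoder knows the side information, and solved it for linear sources. Whether the Heegard–Berger bound is optimal in general is stated as an open question in [8].

For two descriptions, El Gamal and Cover [12] gave an achievable region. It is optimal for the quadratic Gaussian source [13], in the case of no excess rate [14], and when one side decoder recovers a function of the source losslessly [15]. Zhang and Berger [16] enlarged it with a common layer. The region of Venkataramani, Kramer and Goyal [17] coincides with theirs for two descriptions [18]. Shirani and Pradhan [19] obtained further gains from structured codes with three or more descriptions.

Related single-letter channel coding bounds are known to be suboptimal. This was shown for the Han–Kobayashi region in [20] and, recently, for Marton's region in [21]. To our knowledge, no such result was known for either of the two source coding bounds.

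### C. Rearrangement Coding: A Combination of List Decoding and Parallel Repetition

Our decoders follow the pattern of [1, Sec. IV], which in turn comes from [2] and [22]. A decoder lists the descriptions compatible with its observation and intersects the list with an announced bin. It then uses the recovered description to decode what it wants.

Here the description is a permutation of the time indices. It turns a memoryless sequence into groups of dependent letters. Covering by permutations is a technique of Ahlswede [23].

The reason dependent letters can help comes from Feige and Verbitsky [24]. They constructed two-prover games for which winning many parallel copies is about as easy as winning one. Each answer contains the questions of all the copies, so all the copies test the same random predicate. Both of our counterexamples are built on their idea. Our converses use operator norms, which were applied to repeated games in [25].

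### D. Main Contributions and Organization

- We give an achievable rate for recovering two functions of a source at two decoders with arbitrary side information (Theorem 1).
- We show that the Heegard–Berger bound can exceed the optimal rate by a factor approaching $8/7$. For these sources we also prove a converse that determines the optimal rate up to a logarithmic term (Theorem 2).
- We show that the Zhang–Berger region is not the two-description rate-distortion region. It can overestimate the excess rate by an arbitrarily large amount and an arbitrarily large factor (Theorem 3).

Section II gives the definitions, and Sections III–V prove the three theorems. Section VI concludes. The appendices contain the random construction shared by the two counterexamples.

## II. Definitions and Notations

Alphabets are finite, logarithms are to base 2, and $[N]=\{1,\dots,N\}$. A sequence is *$\epsilon$-typical* for a distribution if its empirical distribution is within $\epsilon$ of it in $\ell_1$ distance. We use the standard estimates for sizes of type classes [26, Ch. 2].

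The operator norm of a matrix is denoted by $\|\cdot\|$. It is multiplicative under Kronecker products. It does not increase when we pass to a submatrix, or when we decrease entries of a nonnegative matrix while keeping them nonnegative. A matrix with $b\times b$ blocks, each of norm at most $L$, has norm at most $bL$.

**Definition 1.** In the *side information problem*, $(X^n,Y_1^n,Y_2^n)$ is i.i.d. The encoder maps $X^n$ to a message $M\in[2^{nR}]$. Decoder $i$ uses $(M,Y_i^n)$ to reproduce $Z_i^n$, where $Z_i$ is a given function of $X$. We write $R^*$ for the infimum of rates at which both expected per-letter Hamming distortions can be made arbitrarily small.

**Definition 2.** The *Heegard–Berger bound* at zero distortion is

$$R_{\rm HB}=\inf\Big\{\max_{i}I(X;U_0|Y_i)+I(X;U_1|U_0,Y_1)+I(X;U_2|U_0,Y_2)\Big\}.$$

The infimum is over Markov chains $(U_0,U_1,U_2)-X-(Y_1,Y_2)$ in which $Z_i$ is a function of $(U_0,U_i,Y_i)$.

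**Definition 3.** In the *two-description problem*, an i.i.d. sequence $X^n$ is mapped to messages $M_1,M_2$ of rates $R_1,R_2$. Side decoder $i$ sees $M_i$ and has distortion measure $d_i(x,\hat x_i)$. The central decoder sees both messages and reproduces $X^n$ under Hamming distortion. The *excess rate* $\xi^*$ is the infimum of $R_1+R_2-H(X)$ over rate pairs at which all three expected distortions can be made arbitrarily small.

**Definition 4.** The *Zhang–Berger region* at zero distortion, in the form of [17], consists of the pairs satisfying

$$R_i\ge I(X;U_0,U_i),\qquad i=1,2,$$

$$R_1+R_2\ge I(X;U_0)+I(X;U_0,U_1,U_2,U_3)+I(U_1;U_2|U_0).\tag{1}$$

Here $X$ must be a function of $(U_0,\dots,U_3)$, and a function $\hat X_i$ of $(U_0,U_i)$ must satisfy $d_i(X,\hat X_i)=0$. We write $\xi_{\rm ZB}$ for the infimum of $R_1+R_2-H(X)$ over this region.

The *$\ell$-letter extensions* $R_{\rm HB}^{(\ell)}$ and $\xi_{\rm ZB}^{(\ell)}$ are obtained by treating $\ell$ source letters as one and dividing by $\ell$.

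## III. An Achievable Rate for Two Decoders with Side Information

**Theorem 1.** *Let $\tilde X^m$ have any distribution on $\mathcal X^m$ whose $m$ marginals average to $p(x)$. Generate $(\tilde Y_1^m,\tilde Y_2^m)$ from it through the memoryless channel $p(y_1,y_2|x)$, and let $\tilde Z_i^m$ be the corresponding targets. Then*

$$mR^*\le\max_i\big[mH(X|Y_i)-H(\tilde X^m|\tilde Y_i^m)\big]+H(\tilde Z_1^m|\tilde Y_1^m)+H(\tilde Z_2^m|\tilde Y_2^m).$$

### A. Overview of Coding Strategy

The encoder looks for a permutation that makes its sequence resemble independent copies of $\tilde X^m$. That permutation also creates dependence within each side information sequence. A wrong permutation rarely does so, and hence each decoder can discard most of the codebook. One bin index resolves both of the remaining lists.

Define

$$\tau_X=H(X)-\tfrac1mH(\tilde X^m),\qquad \tau_i=H(Y_i)-\tfrac1mH(\tilde Y_i^m).$$

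Since $H(\tilde Y_i^m|\tilde X^m)=mH(Y_i|X)$, we have

$$\tau_X-\tau_i=H(X|Y_i)-\tfrac1mH(\tilde X^m|\tilde Y_i^m).\tag{2}$$

### B. Details of Coding Strategy

Let $n=mb$ and $\epsilon>0$. For a permutation $\pi$ of $[n]$, let $\pi\mathbf x$ denote the rearranged sequence, cut into $b$ consecutive $m$-tuples.

*1) Code Generation.* Draw $\lceil2^{n(\tau_X+\epsilon)}\rceil$ independent uniform permutations $\pi_w$. Assign each index $w$ to one of $2^{nR_0}$ bins. For $i=1,2$, assign each sequence in $\mathcal Z_i^n$ to one of $2^{nR_i}$ bins. All assignments are uniform and independent.

*2) Encoding Procedure.* Find the first $w$ for which $\pi_w\mathbf x$ is $\epsilon$-typical for $\tilde X^m$. Send the bin indices of $w$, $\mathbf z_1$ and $\mathbf z_2$.

*3) Decoding Procedure.* Decoder $i$ forms the list

$$\mathcal L_i=\{w':\pi_{w'}\mathbf y_i\text{ is }2\epsilon\text{-typical for }\tilde Y_i^m\}$$

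and finds its unique member in the announced bin. Having recovered $w$, it forms the list

$$\mathcal L_i'=\{\mathbf z:(\pi_w\mathbf z,\pi_w\mathbf y_i)\text{ is }2\epsilon\text{-typical for }(\tilde Z_i^m,\tilde Y_i^m)\}$$

and outputs its unique member in the announced bin of $\mathbf z_i$.

### C. Analysis of the Probability of Error

Below, $\delta$ denotes terms that vanish as $n\to\infty$ and then $\epsilon\to0$. With probability tending to one, $\mathbf x,\mathbf y_1,\mathbf y_2$ are $n^{-1/4}$-typical for their single-letter distributions. We restrict attention to this event.

*1) Encoding.* Let $p_{\min}$ be the least positive value of $p(x)$, and let $\eta=n^{-1/4}/p_{\min}$. From the letters of $\mathbf x$, form $\lfloor(1-\eta)b\Pr(\tilde X^m=x^m)\rfloor$ copies of each tuple $x^m$. This uses at most $(1-\eta)np(x)$ copies of the letter $x$, and that many are available. Group the remaining letters arbitrarily.

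The resulting type of $m$-tuples converges to the distribution of $\tilde X^m$. Its type class has $2^{b(H(\tilde X^m)+o(1))}$ members, all of which are rearrangements of $\mathbf x$. A uniform permutation maps $\mathbf x$ uniformly onto its own type class, which has size $2^{n(H(X)+o(1))}$. Each $\pi_w$ therefore succeeds with probability at least $2^{-n(\tau_X+o(1))}$, and the probability that all of them fail vanishes.

*2) The lists contain the true candidates.* The index $w$ depends only on $\mathbf x$ and the permutations. Given these, $\pi_w\mathbf y_i$ is the output of a memoryless channel with input $\pi_w\mathbf x$. By the law of large numbers, the pair is $2\epsilon$-typical with probability tending to one. In that case $w\in\mathcal L_i$ and $\mathbf z_i\in\mathcal L_i'$.

*3) The first bin.* At most $2^{b(H(\tilde Y_i^m)+\delta)}$ sequences are $2\epsilon$-typical for $\tilde Y_i^m$. The type class of $\mathbf y_i$ has size $2^{n(H(Y_i)+o(1))}$, and the permutations are independent of the source. Hence the expected size of $\mathcal L_i$ is at most $2^{n(\tau_X-\tau_i+\delta)}$.

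The bin assignment is independent of $(w,\mathcal L_i)$. So a second member of the list shares the bin of $w$ with probability at most $2^{n(\tau_X-\tau_i+\delta-R_0)}$.

*4) The second bin.* We have $|\mathcal L_i'|\le2^{b(H(\tilde Z_i^m|\tilde Y_i^m)+\delta)}$, and a collision has probability at most $2^{-nR_i}$ times this bound.

Thus the error probability vanishes if $R_0>\max_i(\tau_X-\tau_i)$, $R_i>H(\tilde Z_i^m|\tilde Y_i^m)/m$, and $\epsilon$ is small enough. Together with (2), this proves Theorem 1. ∎

## IV. Suboptimality of the Heegard–Berger Bound

From now on $k\ge2$ is even, $m\ge2$, and

$$N=2^k,\qquad \gamma=2+\tfrac12\log(mk).$$

**Theorem 2.** *Let $\rho=(2m-\frac52)k$. There is a side information problem for which*

$$R^*\le\rho+\frac{k}{2m}+1,\tag{3}$$

$$R_{\rm HB}^{(\ell)}\ge\rho+\frac{k/2-\gamma}{\ell}\qquad\text{for every }\ell\ge1.\tag{4}$$

*When $m=2$, the same problem satisfies*

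$$R^*\ge\tfrac74k-\log(5\sqrt k).\tag{5}$$

### A. The Source

Let $\mathcal S=[N]^m$, and write $s[j]$ for the $j$th component of $s\in\mathcal S$. We label pairs by a function $\chi:\mathcal S\times\mathcal S\to[\sqrt N]$. Define the $\mathcal S\times\mathcal S$ matrices

$$G_c(s,t)=\mathbf 1\{\chi(s,t)=c\},\qquad \Delta_c(s,t)=G_c(s,t)-N^{-1/2}.$$

**Lemma 1.** *There is a labeling $\chi$ with the following properties.*

*(a) Take at most $N$ distinct $s_x\in\mathcal S$, arbitrary labels $c_x$, and at most $N$ distinct $t_y\in\mathcal S$. Then the matrix $[G_{c_x}(s_x,t_y)]_{x,y}$ has norm at most*

$$\Lambda=4\sqrt{mkN}=2^{k/2+\gamma}.$$

*(b) If $S,T$ are independent and uniform on $\mathcal S$ and $C=\chi(S,T)$, then $H(C|S)$ and $H(C|T)$ are at least $k/2-1$.*

*(c) If $m=2$, then $\|\Delta_c\|\le\sigma=4\sqrt k\,N^{3/4}$ for every $c$.*

The proof is in Appendix B. Fix such a labeling. Let $J$ be uniform on $[m]$ and independent of $(S,T)$, and set

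$$X=(J,S,T),\quad Y_1=(J,C,S[J]),\quad Y_2=(J,C,T[J]),\quad Z_1=S,\quad Z_2=T.$$

In words, each decoder wants its own file. It already holds one piece of that file and the label of the pair of files.

### B. Achievability Proof

Apply Theorem 1 with $\tilde X_j=(j,S,T)$ for $j\in[m]$, using the same pair $(S,T)$ for all $j$. The marginals average to the distribution of $X$. The variable $\tilde Y_1^m$ is equivalent to $(S,C)$, so $H(\tilde Z_1^m|\tilde Y_1^m)=0$. Moreover,

$$mH(X|Y_1)=\sum_{j=1}^m\big[(2m-1)k-H(C|S[j])\big]\le m(2m-1)k-mH(C|S),$$

$$H(\tilde X^m|\tilde Y_1^m)=H(T|S,C)=mk-H(C|S).$$

The same calculations hold for decoder 2. Lemma 1(b) now gives

$$R^*\le2(m-1)k-\Big(1-\frac1m\Big)\Big(\frac k2-1\Big),$$

which implies (3).

### C. Converse Proof

All of our lower bounds rest on the following inequality.

**Lemma 2.** *Let $A,B$ be random variables, and let $A'=f(A)$ and $B'=g(B)$. Let $W$ be a nonnegative matrix indexed by the alphabets of $A$ and $B$, with $W(A,B)>0$ almost surely. Suppose that every submatrix whose rows have distinct $f$-values and whose columns have distinct $g$-values has norm at most $L$. Then*

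$$\tfrac12H(A')+\tfrac12H(B')-I(A;B)+\mathbb E\log W(A,B)\le\log L.$$

*Proof.* All sums are over values of positive marginal probability. By Jensen's inequality, the left side satisfies

$$\mathbb E\log\frac{W(A,B)\,p(A)p(B)}{p(A,B)\sqrt{p(A')p(B')}}\le\log\sum_{a,b}\frac{W(a,b)\,p(a)p(b)}{\sqrt{p(f(a))\,p(g(b))}}.$$

For each $a'$, draw $\alpha(a')$ from the distribution of $A$ given $A'=a'$. Independently, draw $\beta(b')$ in the same way. The last sum equals

$$\mathbb E\sum_{a',b'}\sqrt{p(a')}\;W(\alpha(a'),\beta(b'))\;\sqrt{p(b')}.$$

For every realization, this is a submatrix of the stated kind applied to two unit vectors. It is therefore at most $L$. ∎

*1) Reduction to a matrix norm.* For any $U$ jointly distributed with $X^\ell$, define

$$F_\ell(U)=\tfrac12\sum_{i=1}^2I(X^\ell;U|Y_i^\ell)+H(S^\ell|U,Y_1^\ell)+H(T^\ell|U,Y_2^\ell).$$

In the $\ell$-letter version of Definition 2, $I(X^\ell;U_i|U_0,Y_i^\ell)\ge H(Z_i^\ell|U_0,Y_i^\ell)$. Since a maximum is at least an average,

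$$\ell R_{\rm HB}^{(\ell)}\ge\inf_UF_\ell(U).\tag{6}$$

For codes of rate $R$ with vanishing distortion, Fano's inequality gives

$$nR\ge F_n(M)-o(n).\tag{7}$$

Let $V=(U,J^\ell,C^\ell)$, $S'=(S_i[J_i])_{i\le\ell}$ and $T'=(T_i[J_i])_{i\le\ell}$. Then

$$H(X^\ell|Y_1^\ell)\ge\ell(2m-\tfrac32)k,$$

$$H(X^\ell|U,Y_1^\ell)=H(S^\ell,T^\ell|V)-H(S'|V),$$

$$H(S^\ell|U,Y_1^\ell)=H(S^\ell|V)-H(S'|V).$$

Substituting these relations and their counterparts for decoder 2 yields

$$F_\ell(U)\ge\ell(2m-\tfrac32)k-\Big[\tfrac12H(S'|V)+\tfrac12H(T'|V)-I(S^\ell;T^\ell|V)\Big].$$

Fix a value of $V$, and thus $j^\ell$ and $c^\ell$. The matrix $W=G_{c_1}\otimes\dots\otimes G_{c_\ell}$ satisfies $W(S^\ell,T^\ell)=1$. Applying Lemma 2 for each value of $V$, we get

$$F_\ell(U)\ge\ell(2m-\tfrac32)k-\log L_\ell.\tag{8}$$

Here $L_\ell$ is the largest norm of a matrix of the form

$$Q(x,y)=\prod_{i=1}^\ell G_{c_i}(\alpha_i(x),\beta_i(y)),\qquad x,y\in[N]^\ell.$$

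The maximum is over all $j^\ell,c^\ell$ and all maps $\alpha_i,\beta_i:[N]^\ell\to\mathcal S$ such that

$$\alpha_i(x)[j_i]=x_i,\qquad\beta_i(y)[j_i]=y_i.\tag{9}$$

*2) Proof of (4).* Deleting all factors of $Q$ except the first cannot decrease its norm. Partition the resulting matrix into blocks by fixing $(x_2,\dots,x_\ell)$ and $(y_2,\dots,y_\ell)$.

By (9), the values $\alpha_1(x)$ within a block are distinct, and so are the values $\beta_1(y)$. By Lemma 1(a), every block has norm at most $\Lambda$. Hence $L_\ell\le N^{\ell-1}\Lambda$, that is,

$$\log L_\ell\le\ell k-(k/2-\gamma).$$

With (6) and (8), this proves (4).

*3) Proof of (5).* Let $m=2$. Expand $Q$ as

$$Q=\sum_{\mathcal I\subseteq[\ell]}N^{-(\ell-|\mathcal I|)/2}\,Q_{\mathcal I},\qquad Q_{\mathcal I}(x,y)=\prod_{i\in\mathcal I}\Delta_{c_i}(\alpha_i(x),\beta_i(y)).$$

Partition $Q_{\mathcal I}$ into blocks by fixing the coordinates of $x$ and $y$ outside $\mathcal I$. By (9), each block is a submatrix of $\bigotimes_{i\in\mathcal I}\Delta_{c_i}$ with no row or column repeated. Lemma 1(c) therefore gives $\|Q_{\mathcal I}\|\le N^{\ell-|\mathcal I|}\sigma^{|\mathcal I|}$. Summing over $\mathcal I$,

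$$L_\ell\le(\sqrt N+\sigma)^\ell\le(5\sqrt k\,N^{3/4})^\ell.$$

Taking $\ell=n$ in (8) and using (7) proves (5). ∎

### D. Discussion

For $m=2$ and $k=32$, the theorem gives $R^*\le57$ and $R_{\rm HB}\ge59$. For $m=2$ and any $k$, a constant $U_0$ gives $R_{\rm HB}\le2k$. Hence

$$R^*=\tfrac74k+O(\log k),\qquad R_{\rm HB}=2k-O(\log k),$$

and the ratio tends to $8/7$. No source can give a ratio above 2, because $R_{\rm HB}\le H(Z_1|Y_1)+H(Z_2|Y_2)\le2R^*$.

For a prescribed $\ell$, take $m=2\ell$. Then

$$R_{\rm HB}^{(\ell)}-R^*\ge\frac{k/4-\gamma}{\ell}-1,$$

which is unbounded in $k$.

The gain comes from the label. On its own, the label tells a decoder almost nothing, since it depends on the other decoder's file. However, positions carrying the same pair of files must carry the same label. The labels therefore shorten the list of permutations at both decoders at once.

## V. Suboptimality of the Zhang–Berger Region

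In Section IV, the $m$ letters of a group share one label. With two descriptions the same effect can be obtained without rearranging the source.

**Theorem 3.** *Let $\theta=k/2-\gamma-\log m-2$. There is a uniformly distributed source, with $\{0,1\}$-valued distortion measures, for which*

$$\xi^*\le\frac{k}{2m},\qquad \xi_{\rm ZB}^{(\ell)}\ge\frac\theta\ell\quad\text{for every }\ell\ge1.$$

*In particular, $m=k^2$ gives*

$$\xi^*\le\frac1{2k},\qquad \xi_{\rm ZB}^{(\ell)}\ge\frac{k/2-\frac72\log k-4}{\ell}.$$

### A. The Source

Consider an array with a row for each $(s,c)\in\mathcal S\times[\sqrt N]$ and a column for each $t\in\mathcal S$. Call the cell $((s,c),t)$ *bad* if $\chi(s,t)\ne c$. Every column has exactly $N^m(\sqrt N-1)$ bad cells.

Let $q=(2m+1)k^2$. A source letter is

$$X=\big(X',X'',(V_\kappa)_{\kappa\text{ bad}}\big).$$

Its components are independent. The variables $X'$ and $X''$ are uniform on $[N]$, and each *entry* $V_\kappa$ is uniform on $\{0,1\}^q$.

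- Side decoder 1 outputs an index $j\in[m]$, a row $(s,c)$, and values for the entries in that row. Its distortion is zero if $s[j]=X'$ and all those values are correct.
- Side decoder 2 outputs an index $j'\in[m]$, a column $t$, and values for the entries in that column. Its distortion is zero if $t[j']=X''$ and all those values are correct.

In all other cases the distortion is one. If the chosen row and column meet in a bad cell, both side decoders must reproduce the same $q$ bits.

### B. Achievability Proof

Encode $m$ letters at a time. Let $s=(X'_1,\dots,X'_m)$, $t=(X''_1,\dots,X''_m)$ and $c=\chi(s,t)$. Row $(s,c)$ and column $t$ then share no entry.

The second description contains $t$, followed by the entries of column $t$ for all $m$ letters. The first description contains $(s,c)$, then the entries of that row for all $m$ letters, and then all remaining entries outside column $t$ in lexicographic order.

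For the $j$th letter, each side decoder outputs the index $j$ together with its row or column and the corresponding entries. Both have zero distortion. The central decoder knows $s,c,t$, so it can parse both descriptions and recover the block exactly.

All columns have the same number of entries, so both descriptions have fixed length. Each source bit is sent once, and the only overhead is the label. The total length is $mH(X)+k/2$, which gives $\xi^*\le k/(2m)$.

### C. Converse Proof

Consider auxiliary variables admissible for the $\ell$-letter region. They determine $X^\ell$, so (1) gives

$$\ell\,[R_1+R_2-H(X)]\ge I(X^\ell;U_0)+I(U_1;U_2|U_0)\ge I(X;U_0)+I(\hat X_1;\hat X_2|U_0).$$

Here $(X,\hat X_1,\hat X_2)$ denotes the first source letter and its two side reproductions. Since $X$ is uniform, the right side is the average, over the conditional distributions given $U_0$, of

$$\Phi=\log|\mathcal X|-H(X)+I(\hat X_1;\hat X_2).$$

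It suffices to prove $\Phi\ge\theta$ for every distribution of $(X,\hat X_1,\hat X_2)$ with zero side distortions. Fix such a distribution, in which $X$ need not be uniform. We may assume $\Phi\le k/2$.

*1) Bad cells are rare.* Let $K$ be the cell where the chosen row and column meet, and let $\nu=\Pr(K\text{ is bad})$. The row is a function of $\hat X_1$ and the column is a function of $\hat X_2$. When $K=\kappa$ is bad, both reproductions determine $V_\kappa$. Hence

$$I(\hat X_1;\hat X_2)\ge I(\hat X_1;\hat X_2|K)\ge\sum_{\kappa\text{ bad}}p(\kappa)H(V_\kappa|K=\kappa).$$

Also, $H(X)\le H(X|K)+H(K)$, and therefore

$$\log|\mathcal X|-H(X)\ge\sum_{\kappa\text{ bad}}p(\kappa)\big[q-H(V_\kappa|K=\kappa)\big]-H(K).$$

Adding the two inequalities gives $\nu q\le\Phi+H(K)$. Since $H(K)\le2mk+k/2$, we obtain $\nu q\le(2m+1)k$, and so $\nu\le1/k$.

*2) Avoiding bad cells is costly.* Let $A=(j,s,c)$ and $B=(j',t)$ be the choices made by the side decoders. Put $f(A)=s[j]=X'$, $g(B)=t[j']=X''$, and

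$$W(A,B)=G_c(s,t)+1/N.$$

Then $\mathbb E\log W(A,B)\ge-\nu k\ge-1$.

Consider a submatrix of $W$ with distinct $f$-values and distinct $g$-values. It has at most $N$ rows and $N$ columns, so the constant term contributes at most 1 to its norm. Partition the other term into $m\times m$ blocks according to $(j,j')$. Within a block the values of $s$ are distinct, and so are the values of $t$. By Lemma 1(a), the submatrix has norm at most $m\Lambda+1\le2m\Lambda$.

Lemma 2 now gives

$$I(\hat X_1;\hat X_2)\ge I(A;B)\ge\tfrac12H(X')+\tfrac12H(X'')-1-\log(2m\Lambda).$$

Finally,

$$\log|\mathcal X|-H(X)\ge2k-H(X')-H(X'')\ge k-\tfrac12H(X')-\tfrac12H(X'').$$

Adding the last two displays yields $\Phi\ge k-2-\log m-\log\Lambda=\theta$. ∎

### D. Remarks

*Comment V.1.* Both gaps persist at small positive distortions. In Section IV, Fano's inequality changes (6) by a term that vanishes with the distortions. In this section, $\Phi$ is continuous on a compact simplex. So for each $\eta>0$ there is a $\mu$ such that $\Phi+\mu\,\mathbb E(d_1+d_2)\ge\theta-\eta$ for all distributions. We average this over $U_0$ and apply Fano's inequality at the central decoder. The optimal rates can only decrease when distortion is allowed.

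*Comment V.2.* Ahlswede's theorem [14] shows that the single-letter region is tight when the excess rate is exactly zero. Theorem 3 shows that this has no approximate version that is uniform over alphabets.

*Comment V.3.* In Theorem 2 the side information is a function of the source. The example therefore also covers an encoder that knows the side information, as in [4] and [11].

## VI. Conclusions

We applied list-and-bin decoding to permutations of the source and obtained rates below the Heegard–Berger bound. For one family of sources these rates are optimal up to a logarithmic term. The same random labeling gave two-description codes outside the Zhang–Berger region. In both problems, no fixed number of letters closes the gap for all sources.

Our examples use large alphabets, and we have not found a general formula for either problem. Two questions that we leave open are whether the Zhang–Berger region is tight for a binary source with Hamming distortion, and where in $[8/7,2]$ the largest ratio $R_{\rm HB}/R^*$ lies.

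## Appendix A: Background Results

We use three standard facts.

1. *Hoeffding's inequality* [27, Sec. 2.2]. Consider independent centered random variables lying in intervals of lengths $l_i$. Their sum is at least $\tau>0$ with probability at most $\exp(-2\tau^2/\sum_il_i^2)$.

2. *Nets* [27, Secs. 4.2 and 4.4]. There is a set $\mathcal N$ of at most $9^N$ unit vectors in $\mathbb R^N$ such that every real $N\times N$ matrix $B$ satisfies $\|B\|\le2\max_{u,v\in\mathcal N}u^{\mathsf T}Bv$.

3. *The matrix Bernstein inequality* [28, Theorem 1.6]. Let $B_i$ be independent centered $d\times d$ matrices with $\|B_i\|\le1$. Suppose that $\|\sum_i\mathbb EB_iB_i^{\mathsf T}\|$ and $\|\sum_i\mathbb EB_i^{\mathsf T}B_i\|$ are at most $v$. Then

$$\Pr\Big(\big\|\textstyle\sum_iB_i\big\|\ge\tau\Big)\le2d\exp\Big(-\frac{\tau^2/2}{v+\tau/3}\Big).$$

## Appendix B: Proof of Lemma 1

Choose the labels $\chi(s,t)$ independently and uniformly, and put $p=N^{-1/2}$.

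*Property (a).* It suffices to consider exactly $N$ rows and $N$ columns. For a fixed choice, subtract $p$ from every entry and call the result $B$. The pairs $(s_x,t_y)$ are distinct, so the entries of $B$ are independent and centered. For unit vectors $u,v$, Hoeffding's inequality gives

$$\Pr\big(u^{\mathsf T}Bv\ge\sqrt{2mkN}\big)\le e^{-4mkN}.$$

The number of choices of rows, labels, columns and net vectors is at most $N^{(2m+1/2)N}\,9^{2N}\le e^{3mkN}$, where we used $m,k\ge2$. So, except with probability $e^{-mkN}\le e^{-16}$, all the matrices in (a) have norm at most

$$pN+2\sqrt{2mkN}\le4\sqrt{mkN}.$$

*Property (b).* Let $\bar T$ be an independent copy of $T$. For fixed $\chi$, put $\omega=\Pr(\chi(S,T)=\chi(S,\bar T))$. We always have $\omega\ge p$, and Jensen's inequality gives $H(C|S)\ge-\log\omega$.

Over the choice of $\chi$, $\mathbb E(\omega-p)\le N^{-m}$. By Markov's inequality, $\omega>2p$ with probability at most $N^{-m}/p\le1/8$. The same argument applies to $H(C|T)$. Thus (b) fails with probability at most $1/4$.

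*Property (c).* Write $\Delta_c$ as a sum of independent single-entry matrices. Apply the matrix Bernstein inequality with $d=N^2$, $v=N^{3/2}$ and $\tau=\sigma$. Since $\sigma/3\le v$,

$$\Pr(\|\Delta_c\|\ge\sigma)\le2N^2e^{-4k}.$$

A union bound over the labels shows that (c) fails with probability at most $2N^{5/2}e^{-4k}<0.03$.

The three failure probabilities sum to less than one, so a suitable labeling exists. ∎
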